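\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Homeo}{Homeo}

\title{Minimal foliations by planes and cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed, oriented, irreducible and atoroidal 3-manifold. We show that if $M$ admits a co-oriented taut foliation, then it admits one in which every leaf is a dense plane or a dense cylinder. For these manifolds this settles the plane-and-cylinder case of a question of Calegari~\cite{Cal03}, and shows that tautness is the only obstruction to minimality.
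\end{abstract}

\maketitle

\section{Introduction}

Two basic features of a foliation are the topology of its leaves and the way they accumulate. This paper is about foliations of 3-manifolds for which both are as simple as possible:

\begin{defn}
A codimension one foliation of a closed 3-manifold is \textit{taut} if every leaf meets a closed transversal, and \textit{minimal} if every leaf is dense. It is a \textit{foliation by planes and cylinders} if every leaf is homeomorphic to $\R^2$ or to $S^1\times\R$.
\end{defn}

Planes alone are too few, since the only closed orientable 3-manifold foliated by planes is $T^3$~\cite{Ima,Gab90}. Calegari's problem list asks what happens for other lists of surfaces, and singles out planes and cylinders in the accompanying remarks:

\begin{qn}[\cite{Cal03}, Question 2.3, topological version]
Fix a collection $\mathcal C$ of surfaces. Which 3-manifolds have a taut foliation with every leaf homeomorphic to a member of $\mathcal C$?
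\label{qn:cal}
\end{qn}

The standard foliations by planes and cylinders on hyperbolic 3-manifolds come from flows. They are the weak stable foliations of Anosov flows, and the stable laminations of pseudo-Anosov flows filled in with saddles; the latter are not minimal. As for minimality, Meigniez~\cite{Mei} proved that every closed connected manifold of dimension at least four with zero Euler characteristic has a minimal codimension one foliation. In dimension three a minimal foliation must be taut, and constructions are known for particular families of manifolds (see for example~\cite{ADMV}). A given taut foliation need not collapse to a minimal one, because it may contain a genuine lamination (see the remarks after Question 2.1 in~\cite{Cal03}). We show that on an atoroidal manifold both properties can always be achieved, and at the same time:

\begin{thm}
Let $M$ be a closed, connected, oriented and irreducible 3-manifold containing no incompressible torus. The following are equivalent:
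\begin{enumerate}
\item $M$ admits a co-oriented taut foliation;
\item $M$ admits a co-oriented minimal foliation;
\item $M$ admits a co-oriented minimal foliation by planes and cylinders.
\end{enumerate}
\label{thm:main}
\end{thm}

By Gabai's theorem~\cite{Gab83}, all three hold for every closed oriented hyperbolic 3-manifold with positive first Betti number.

The proof has three steps. We first find a foliation with no invariant transverse measure, treating rational homology spheres and manifolds with positive first Betti number separately. We then perturb it until all leaves are planes and cylinders. After this, the only obstacles to minimality are finitely many ideal polygon bundles in the complement of a minimal set. In the last step we remove these one at a time, by refilling a bundle with saddles that turn in a suitable direction and then diverting every leaf into it.

The second and third steps use the same operation, a shear along a bi-infinite strip whose two ends spiral onto curves with contracting holonomy. The second step needs no hypothesis on the manifold, and gives a genericity statement:

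\begin{thm}
Let $\Phi$ be a flow on a closed, connected, oriented 3-manifold. Among the co-oriented foliations transverse to $\Phi$ that have no invariant transverse measure, the foliations by planes and cylinders are residual, and hence dense, in the $C^0$ topology.
\label{thm:generic}
\end{thm}

This also answers the same case of Question~\ref{qn:cal} for toroidal rational homology spheres:

\begin{cor}
A rational homology 3-sphere admits a co-oriented foliation by planes and cylinders if and only if it admits a co-oriented taut foliation.
\label{cor:qhs}
\end{cor}

Several of our tools have a history. Carrying a modification along leaves to a curve with holonomy is the method of Eliashberg-Thurston~\cite{ET}, developed for $C^0$ foliations by Bowden~\cite{Bow} and Kazez-Roberts~\cite{KR}. Absorbing unwanted holonomy in a spiral is central to Li's work on laminar branched surfaces~\cite{Li}. Perturbations that remove compact leaves of higher genus were found by Bonatti-Firmo~\cite{BF} and Tsuboi~\cite{Tsu}. The saddle fillings and the commutator trick are due to Gabai~\cite{Gab83}; see also~\cite{Cal07}, Example 4.22.

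\begin{rem}
Our foliations are topological. They can be isotoped to have smooth leaves and a continuous tangent plane field~\cite{Cal01}, but we claim no transverse regularity. We also do not claim that the minimal foliation in Theorem~\ref{thm:main} is close to the given one. It need not come from an Anosov flow: the non-integral surgeries on the figure-eight knot satisfy (1) by~\cite{Rob} and carry no Anosov flow by~\cite{Yu}. Finally, the hypothesis on tori cannot be dropped. A circle bundle over a surface of genus $g\geq 2$ with Euler number greater than $2g-2$ satisfies (1), but by~\cite{Bri} and the Milnor-Wood inequality it does not satisfy (2).
\end{rem}

\medskip

\textbf{Organisation of the paper.} Section~\ref{sec:2} produces curves with contracting holonomy in foliations without invariant measures. Section~\ref{sec:3} shows that such foliations exist. Section~\ref{sec:4} introduces the shear and proves Theorem~\ref{thm:generic}. Section~\ref{sec:5} treats exceptional minimal sets and proves Theorem~\ref{thm:main}.

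\section{Invariant measures and absorbing curves}
\label{sec:2}

Throughout, $M$ is a closed, connected, oriented 3-manifold, and foliations are topological, co-oriented and of codimension one. Each is transverse to an oriented one-dimensional foliation $\Phi$ (\cite{HH}, Chapter IV), which we parametrise as a flow $\Phi^t$. This means that $M$ is covered by the interiors of \textit{boxes}: embedded copies of $D\times[-2,2]$, with $D$ a closed disk, whose horizontal disks (\textit{plaques}) lie in leaves and whose vertical segments run positively along orbits.

A \textit{transversal} is a compact arc in an orbit. A \textit{holonomy map} is a homeomorphism between transversals defined by a continuous family of leafwise paths. An \textit{invariant measure} is a nonzero system of finite Borel measures on transversals, compatible with restriction and with holonomy maps. A \textit{minimal set} is a minimal nonempty closed union of leaves. A \textit{fence} over a compact subset $\Gamma$ of a leaf is an embedded set $\{\Phi^t(z):z\in\Gamma,\ |t|\leq\varepsilon\}$.

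We use Novikov's theorem in its $C^0$ form~\cite{Nov,Sol}: if there is no Reeb component and no sphere leaf, then leaves are $\pi_1$-injective, and in the universal cover a leaf meets a transversal at most once. This applies to foliations without invariant measures, since they have no compact leaves.

\begin{defn}
An \textit{absorbing curve} for a minimal set $K$ is an oriented simple closed curve $c$ in a leaf of $K$ such that, on one side of the leaf, the holonomy along $c$ is a contraction towards $c$ and $K$ accumulates on $c$. Starting near $c$ on that side and going around $c$ forever gives a \textit{spiral} of $c$. This is an embedded ray in a fence over $c$. It is proper in its leaf, and its closure in $M$ is its union with $c$.
\end{defn}

The aim of this section is to find absorbing curves away from any prescribed obstacle:

\begin{prop}
Let $\F$ be a foliation without invariant measure, $K$ a minimal set, and $C$ a closed subset of $M$ contained in finitely many leaves. Then $K$ has an absorbing curve disjoint from $C$.
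\label{prop:absorb}
\end{prop}

\subsection{Preliminaries}

Let $\X(\Phi)$ be the set of foliations transverse to $\Phi$. The \textit{$C^0$ topology} on it is that of locally uniform convergence of plaques. Explicitly, fix $\F\in\X(\Phi)$ and finitely many of its boxes such that the sets $\inte D\times(-\frac14,\frac14)$ cover $M$. Consider the foliations for which, in each of these boxes, the plaque through each $(z,t)$ with $|t|\leq 1$ is the graph of a function $f(z,t;\cdot):D\to[t-\frac14,t+\frac14]$. They form a neighbourhood of $\F$, metrised by the uniform distance between the functions $f$.

This metric is complete. Indeed, the identity $f(w,f(z,t;w);\cdot)=f(z,t;\cdot)$ passes to uniform limits, so the limiting graphs are pairwise equal or disjoint. Being limits of plaques, they agree on overlaps of boxes and form a foliation. Hence $\X(\Phi)$ is a Baire space. A leafwise path of $\F$ can be pushed along $\Phi$ into a leaf of any nearby foliation, and its holonomy varies continuously with the foliation.

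Call a transversal $I$ a \textit{doubling interval} if there are two holonomy maps $a,b:I\to\inte I$ with disjoint images. The next lemma is essentially due to Sacksteder~\cite{Sac}. We include a proof, modelled on the construction of Haar measure.

\begin{lem}
For $\F\in\X(\Phi)$ the following are equivalent:
\begin{enumerate}
\item $\F$ has no invariant measure;
\item no minimal set of $\F$ supports an invariant measure;
\item every leaf of $\F$ meets the interior of a doubling interval.
\end{enumerate}
The foliations with these properties form an open subset $\X_0(\Phi)$ of $\X(\Phi)$.
\label{lem:doubling}
\end{lem}

\begin{proof}
Clearly (1) implies (2). An invariant measure $\mu$ satisfies $\mu(I)\geq 2\mu(I)$ on a doubling interval, so $\mu(I)=0$. Hence (3) implies (1). By compactness of $M$, condition (3) is witnessed by finitely many intervals and holonomy maps, so it is open.

The closure of every leaf contains a minimal set. So to see that (2) implies (3), we take a minimal set $K$ that meets the interior of no doubling interval, and construct an invariant measure on it. We may assume $K$ is not a compact leaf. Fix $x\in K$ and transversals $B_n$ shrinking to $x$, with $x\in\inte B_n$. For a transversal $J$, let $N_n(J)$ be the largest number of pairwise disjoint images of $B_n$ under holonomy maps that fit in $J$.

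This number is finite. Otherwise arbitrarily short subintervals of $J$ would contain two disjoint images, and these subintervals would accumulate at a point of $K$. By minimality a holonomy map carries a neighbourhood of that point into $\inte B_n$, so $B_n$ would be doubling.

The function $N_n$ is monotone, invariant under holonomy maps, and zero on transversals missing $K$. It is additive up to an error of at most one when a transversal is cut in two. Fix a transversal $J_0$ whose interior meets $K$. The leaf of $x$ meets $\inte J_0$ infinitely often, so $N_n(J_0)\to\infty$. Any transversal $J$ can be cut into finitely many pieces, each of which misses $K$ or is carried into $J_0$ by holonomy. So $N_n(J)/N_n(J_0)$ is bounded. Its limit along a non-principal ultrafilter is an additive, holonomy invariant function of $J$, equal to $1$ on $J_0$. The associated Lebesgue-Stieltjes measures form an invariant measure supported on $K$.
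\end{proof}

\subsection{Finding absorbing curves}

\begin{proof}[Proof of Proposition~\ref{prop:absorb}]
By Lemma~\ref{lem:doubling}, $K$ meets a doubling interval $I$ with maps $a,b$. Let $E\subset I$ be the set of points at which the path defining $a$, or the one defining $b$, meets $C$. It is closed, and it is countable because each leaf meets $I$ in a countable set. For $\omega\in\{a,b\}^{\mathbb N}$ put $I_\omega=\bigcap_k\omega_1\cdots\omega_k(I)$. These sets are pairwise disjoint, so
$$\widehat E=\{\omega: I_\omega\cap E\neq\varnothing\}$$
is closed and countable.

We claim that some periodic sequence has all its shifts outside $\widehat E$. The space $\{a,b\}^{\mathbb N}$ contains uncountably many pairwise disjoint nonempty closed shift invariant sets, for instance the Sturmian ones. One of them, say $Y$, misses $\widehat E$. By compactness there is $k$ such that no block of length $k$ occurring in $Y$ begins a sequence in $\widehat E$. Take $\omega\in Y$ and positions $i<j$ at which the same block of length $k$ starts, and put $w=\omega_i\cdots\omega_{j-1}$. Every block of length $k$ in $www\cdots$ occurs in $\omega$, which proves the claim.

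Regard $w$ as a holonomy map $I\to I$. Its image misses one of $a(I),b(I)$, so it moves some $y\in K\cap I$. The points $w^n(y)\in K$ converge strictly monotonically to a fixed point $p\in K$. The paths defining $w$ give a leafwise loop at $p$, which misses $C$ by the claim. Its holonomy moves points of $K$ arbitrarily close to $p$.

The loop lies in a connected open subset $O$ of its leaf that misses $C$. The group $\pi_1(O)$ is normally generated by simple closed curves, and the loops whose holonomy germ is the identity on $K$ form a normal subgroup. So there is a simple closed curve $c_0\subset O$ whose holonomy $h$ moves points of $K$ arbitrarily close to $c_0$. Take a fence over $c_0$ that misses $C$, and such a point $y'$ in it. After reversing $c_0$ if necessary, $h$ moves $y'$ towards $c_0$. Then $h^n(y')$ converges to a fixed point in $K$, and the closed curve through this point in the fence is absorbing.
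\end{proof}

\section{Removing compact leaves}
\label{sec:3}

Here we supply the foliations to which Proposition~\ref{prop:absorb} will be applied:

\begin{prop}
Suppose $M$ admits a taut foliation, and is either a rational homology sphere or irreducible and atoroidal. Then $M$ admits a foliation without invariant measure.
\label{prop:nomeasure}
\end{prop}

Let $S$ be a compact leaf and $\gamma\subset S$ a non-separating simple closed curve, with intersection homomorphism $\varphi:\pi_1(S)\to\mathbb Z$. We say that a side of $S$ has \textit{type $\gamma$} if the holonomy on that side is $g\mapsto h^{\varphi(g)}$, for a germ $h$ with no fixed point off $S$. Suspending $g\mapsto k^{\varphi(g)}$, where $k\in\Homeo_+([0,1])$ has no interior fixed point, gives a foliation of $S\times[0,1]$ whose two inner sides have type $\gamma$. We call it a \textit{suspension of type $\gamma$}.

\begin{proof}[Proof of Proposition~\ref{prop:nomeasure}]
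An invariant measure defines a class in $H^1(M;\R)$ that is positive on any closed transversal meeting its support. So on a rational homology sphere a taut foliation has none.

Now suppose $M$ is irreducible and atoroidal with $b_1(M)>0$. By~\cite{Gab83}, Theorem 5.5, $M$ has a taut foliation of finite depth. This means that each leaf $L$ has a depth in $\mathbb N$, compact leaves having depth zero, and that $\overline L-L$ consists of leaves of smaller depth. The compact leaves have genus at least two, and every leaf has a compact leaf in its closure.

The union of the compact leaves is closed~\cite{Hae}, and compact leaves close to a given one are parallel to it. So either $M$ fibres over the circle with a compact leaf as fibre, or all compact leaves lie in finitely many disjoint products $W_j=S_j\times[0,1]$ bounded by leaves, where a product may degenerate to a single leaf. In the fibred case we use instead the foliation obtained by gluing the two ends of a suspension of some type $\gamma$. It has depth one and a single compact leaf. So we may assume we are in the second case.

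\medskip
\textit{Step 1: each outer side of each $W_j$ can be given a type.} Let $S$ be the boundary leaf in question and $[0,\delta)$ a short outward arc of an orbit, with $(0,\delta)$ meeting no compact leaf. Let $L$ be a leaf of least depth meeting $(0,\delta)$. Then $L\cap(0,\delta)$ is countable and closed in $(0,\delta)$. It therefore has an isolated point, and so is discrete. It accumulates at $0$, since a least point would be fixed by the holonomy of $\pi_1(S)$ and would lie on a compact leaf.

Near $0$ this set is thus a sequence $x_0>x_1>\cdots$. The holonomy shifts its indices, which defines a homomorphism $\varphi:\pi_1(S)\to\mathbb Z$. It is nonzero because $L$ is not compact. Passing to an arithmetic subsequence we make $\varphi$ onto, so that it is dual to a non-separating simple closed curve $\gamma$.

Let $S_\gamma$ be $S$ cut along $\gamma$. For large $k$, loops in $S_\gamma$ fix $x_k$. So a collar of $S$ is the union of $S$ and a staircase of foliated products $Q_k=S_\gamma\times[x_{k+1},x_k]$, $k\geq k_0$. Each $Q_k$ has two vertical boundary annuli, and the second one of $Q_k$ is the first one of $Q_{k+1}$. Every $f\in\Homeo_+([0,1])$ is conjugate to $f^2$, and is therefore a commutator. Since $S_\gamma$ has positive genus, we can refoliate $Q_{k_0}$ so that its first annulus is unchanged and its second has trivial holonomy. Foliate the remaining $Q_k$ as products. The side now has type $\gamma$, and every leaf entering the collar accumulates on $S$.

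\medskip
\textit{Step 2: refoliating $W_j$.} Suppose the two outer sides of $W_j$ have types $\gamma$ and $\gamma'$. There is a sequence $\gamma=\gamma_0,\gamma_1,\ldots,\gamma_n=\gamma'$ of non-separating curves in $S_j$, with $n\geq2$, in which consecutive curves are disjoint and their union does not separate. Indeed, the graph of non-separating curves is connected (\cite{FM}, Theorem 4.4). If two consecutive curves together separate, then one of the two pieces has positive genus, and we insert a non-separating curve from that piece.

Replace $W_j$ by a stack of suspensions of types $\gamma_1,\ldots,\gamma_{n-1}$. There are now finitely many compact leaves, and every leaf has one in its closure. The two sides of each compact leaf have types that are disjoint curves with connected complement.

\medskip
\textit{Step 3: opening the compact leaves.} Let $S$ be a compact leaf with lower type $\beta$ and upper type $\gamma$, and $[-\delta,\delta]$ a short transversal meeting $S$ at $0$. Near $S$ the foliation is obtained from a product foliation over $S$ cut along $\beta\cup\gamma$, by regluing along $\gamma$ by a map $a$ and along $\beta$ by a map $b$. Here $a$ fixes the negative side pointwise and contracts the positive side towards $0$, and $b$ does the opposite.

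Since $\beta$ and $\gamma$ are disjoint, we may change $a$ and $b$ freely on a small interval $(-2\eta,2\eta)$. Put $I=[-\eta,\eta]$ and arrange that
$$a(I)\subset(-\eta,0),\quad b(I)\subset(0,\eta),\quad a(t)<t\ \text{ for }t\geq\eta,\quad b(t)>t\ \text{ for }t\leq-\eta.$$
As $S-(\beta\cup\gamma)$ is connected, $a$ and $b$ are holonomy maps of the same transversal. So $I$ is a doubling interval, and iterating $a$ or $b$ takes every point of $[-\delta,\delta]$ into $\inte I$.

Do this at each compact leaf. A new leaf missing all the transversals $[-\delta,\delta]$ would be an old leaf with no compact leaf in its closure, which is impossible. By Lemma~\ref{lem:doubling} the new foliation has no invariant measure.
\end{proof}

\section{Shearing and generic leaves}
\label{sec:4}

The goal of this section is Theorem~\ref{thm:generic}. We show that the holonomy along a curve can be changed without affecting the other loops of a given graph, and then apply the Baire category theorem.

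\subsection{Tubes}

\begin{defn}
Let $J$ be a transversal, identified with an interval of $\R$. A \textit{tube} for $\F$ is a continuous injection $\iota:[0,1]\times\R\times J\to M$ with $\iota(1,0,t)=t$, such that:
\begin{enumerate}
\item each strip $\iota([0,1]\times\R\times\{t\})$ lies in a leaf, and each fibre $\iota(\{(s,r)\}\times J)$ is a transversal;
\item for $i=1,2$, the $i$-th end of the tube is obtained by lifting an annular neighbourhood $A_i$ of an absorbing curve along an interval of its spirals;
\item $A_1$, $A_2$ and the image of $\iota$ are pairwise disjoint.
\end{enumerate}
For $e\in\Homeo_+(J)$ put $e_s(t)=(1-s)t+se(t)$. The \textit{shear} $\F_e$ is obtained from $\F$ by replacing the strips of the tube by the surfaces $\{\iota(s,r,e_s(t)):(s,r)\in[0,1]\times\R\}$, $t\in J$.
\end{defn}

The closure of a tube is its union with $A_1\cup A_2$, and the diameter of its fibres tends to zero as $|r|\to\infty$.

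\begin{lem}
The shear $\F_e$ belongs to $\X(\Phi)$, and $\F_e\to\F$ as $e$ tends uniformly to the identity.
\label{lem:shear}
\end{lem}

\begin{proof}
Let $H$ act on the fibres of the tube by $e_s$, let $H'$ act by $e_s\circ e^{-1}$, and extend both by the identity. Then $H$ is a homeomorphism of the complement of the closure of the side $\{s=1\}$, and $H'$ is one of the complement of the closure of the side $\{s=0\}$. Continuity along $A_1\cup A_2$ holds because the fibres shrink. These two open sets cover $M$. On them $H$ and $H'$ preserve orbits and carry $\F$ to $\F_e$. Both tend uniformly to the identity with $e$.
\end{proof}

\begin{lem}
Let $\F\in\X_0(\Phi)$, let $\Gamma$ be a finite graph embedded in a leaf $L$, and let $\sigma$ be an oriented arc inside an edge of $\Gamma$, ending at $x$. Suppose that the components of $L-\Gamma$ on the two sides of $\sigma$ are not relatively compact in $L$. Then there is a tube with $x\in\inte J$ and $\iota([0,1]\times\{0\}\times\{x\})=\sigma$, which meets some fence over $\Gamma$ only in $\iota([0,1]\times\{0\}\times J)$.
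\label{lem:tube}
\end{lem}

\begin{proof}
Let $\Omega\subset L$ be open, with compact frontier in $L$, and not relatively compact. Write $\Lambda(\Omega)$ for the set of limits in $M$ of sequences in $\Omega$ that leave every compact subset of $L$. The plaques through the terms of such a sequence eventually miss the frontier. So $\Lambda(\Omega)$ is a nonempty closed union of leaves. We will use the following observation.
\begin{quote}
$(*)$ If $\Lambda(\Omega)$ contains a minimal set $K$, and $c$ is an absorbing curve for $K$ that misses the frontier of $\Omega$, then $\Omega$ contains spirals of $c$ arbitrarily close to $c$.
\end{quote}
Indeed, $K$ meets the contracting side of a thin fence over $c$, hence so does $\Omega$, and a spiral in this fence cannot leave $\Omega$.

Let $\Omega_1,\Omega_2$ be the components in the statement, possibly equal, and choose minimal sets $K_i\subset\Lambda(\Omega_i)$. By Proposition~\ref{prop:absorb} and $(*)$, $\Omega_i$ contains a spiral $r_i'$ of an absorbing curve $c_i'\subset K_i$ disjoint from $\Gamma$. Join $r_i'$ to the $i$-th side of $\sigma$ by a path in $\Omega_i$. This path may cross $c_1'$ or $c_2'$, so we choose absorbing curves a second time.

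Let $C$ be the union of $\Gamma$, the two paths, the $r_i'$ and the $c_i'$. It is closed and lies in at most three leaves. By Proposition~\ref{prop:absorb}, choose absorbing curves $c_1$ for $K_1$ missing $C$, and $c_2$ for $K_2$ missing $C\cup c_1$. Let $\Omega_i'$ be the component of $L-(\Gamma\cup c_1\cup c_2)$ on the $i$-th side of $\sigma$. It contains $r_i'$, so $\Lambda(\Omega_i')$ contains $c_i'$ and therefore $K_i$. The curve $c_i$ may lie in the frontier of $\Omega_i'$, but a spiral of $c_i$ in a thin fence misses $\Gamma\cup c_1\cup c_2$. So the argument for $(*)$ gives a spiral $r_i\subset\Omega_i'$ of $c_i$, and we can take $r_1$ and $r_2$ disjoint.

Take a short arc crossing $\sigma$, with halves $\tau_i\subset\Omega_i'$. We join $\tau_i$ to $r_i$ within $\Omega_i'$ so as to form an embedded line $\ell$. Removing finitely many disjoint proper rays does not disconnect an open surface, so this is immediate unless $\Omega_1'=\Omega_2'$. In that case, first join $\tau_1$ to $r_1$, avoiding $\tau_2$ and $r_2$. The resulting line connects two different ends of $\Omega_1'$, so it does not separate, and we join $\tau_2$ to $r_2$ in its complement.

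The line $\ell$ meets $\Gamma$ once, it misses $c_1\cup c_2$, and its closure is $\ell\cup c_1\cup c_2$. Choose thin annuli $A_i$ about $c_i$, disjoint from $\Gamma$, from $\ell$ and from each other. Thicken $\ell$ to a strip in $L$ that misses the $A_i$, meets $\Gamma$ exactly in $\sigma$, and is the lift of $A_i$ far out along $r_i$. Transport a transversal $J$ about $x$ over this strip. For small $J$, its image at each end lies in a fundamental domain of the contraction, so the two ends of the resulting tube are embedded. The rest of the strip is compact. So after shrinking $J$ again the whole tube is embedded, and misses the $A_i$ and the rest of a thin fence over $\Gamma$.
\end{proof}

In the situation of Lemma~\ref{lem:tube}, let $b\subset\Gamma$ be a simple closed curve containing $\sigma$, oriented like $\sigma$ and based at $x$, with holonomy $h$. Extend $e$ by the identity. On a neighbourhood of $x$ that does not depend on $e$,
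\begin{equation}
\text{the holonomy of $\F_e$ along $b$ is $e\circ h$,}
\label{eq:hol}
\end{equation}
while loops in $\Gamma$ that avoid $\inte\sigma$ keep their holonomy. We are free to restrict the tube to a smaller transversal about $x$.

\subsection{Generic foliations}

Let $\Gamma$ be a circle or a figure eight. An \textit{$\varepsilon$-lift} of a map $\gamma:\Gamma\to M$ to a foliation is a leafwise map of the form $z\mapsto\Phi^{\tau(z)}(\gamma(z))$, with $\tau:\Gamma\to[-\varepsilon,\varepsilon]$ continuous. We call $\F\in\X_0(\Phi)$ \textit{generic} if, for every such $\gamma$ that is leafwise for $\F$ and every $\varepsilon>0$, all foliations sufficiently close to $\F$ admit an $\varepsilon$-lift of $\gamma$.

\begin{lem}
The generic foliations are residual in $\X_0(\Phi)$.
\label{lem:generic}
\end{lem}

\begin{proof}
Let $C(\gamma,\varepsilon)$ be the set of foliations admitting an $\varepsilon$-lift of $\gamma$. It is closed by the Arzel\`a-Ascoli theorem, since the plaques of a convergent sequence of foliations are equicontinuous. So its frontier is nowhere dense. Remove these frontiers for all rational $\varepsilon$ and all $\gamma$ in a countable dense set of maps.

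Let $\F$ be a remaining foliation, $\gamma$ leafwise for $\F$, and $\varepsilon$ rational. Choose $\gamma'$ in the countable set very close to $\gamma$. Then $\F$ lies in $C(\gamma',\varepsilon/2)$, and hence in its interior. For a foliation near $\F$, pushing $\gamma$ along $\Phi$ into the plaques through an $\varepsilon/2$-lift of $\gamma'$ gives an $\varepsilon$-lift of $\gamma$.
\end{proof}

\begin{lem}
Let $\F$ be generic, and $b$ a simple closed curve in a leaf that bounds no compact subsurface of the leaf. Then the holonomy germ of $b$ is not the identity.
\label{lem:nontrivial}
\end{lem}

\begin{proof}
Suppose it is. Apply Lemma~\ref{lem:tube} with $\Gamma=b$, taking $J$ so small that the holonomy is the identity on $J$. If $e$ has no fixed point in $\inte J$, then by~\eqref{eq:hol} there is no $\varepsilon$-lift of $b$ to $\F_e$, for a small $\varepsilon$ independent of $e$. Letting $e$ tend to the identity contradicts Lemma~\ref{lem:shear} and the genericity of $\F$.
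\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\F$ be generic. Its leaves are orientable and non-compact, so it suffices to show that they are planar and have at most two ends. We rule out the following two cases in turn.

\textit{Case 1: some leaf $L$ has positive genus.} Let $\Gamma=a\cup b\subset L$ consist of two simple closed curves crossing once. Then $L-\Gamma$ is connected.

\textit{Case 2: all leaves are planar, and some leaf $L$ has at least three ends.} Choose a pair of pants in $L$ whose three complementary components are non-compact, and let $\Gamma=a\cup b$ be a figure eight spine of it.

In both cases Lemma~\ref{lem:tube} applies to an arc $\sigma\subset b$ ending at $x$. Let $h$ be the holonomy along $b$. Let $g$ be the holonomy along the loop that goes from $x$ to the vertex of $\Gamma$, around $a$, and back, without crossing $\sigma$. Put $Z=\Fix(g)\cap\Fix(h)$.

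We claim that $g$ is not the identity near any $t\in Z$ close to $x$. The graph $\Gamma$ lifts to an embedded graph $a_t\cup b_t$ in the leaf of $t$. In Case 1, $a_t$ crosses $b_t$ once and so does not separate. In Case 2, $a_t$ is essential in $M$ by Novikov's theorem, and its leaf is planar. Either way $a_t$ bounds no compact subsurface, and the claim follows from Lemma~\ref{lem:nontrivial}.

In particular $Z$ is nowhere dense near $x$, and we can shrink $J$ so that its endpoints are not in $Z$. Cover $Z\cap J$ by finitely many disjoint, very short intervals $[u,v]\subset\inte J$, each meeting $Z$ and with $u,v\notin Z$. By the claim, each contains a point $z\in(u,v)\cap(h(u),h(v))$ with $g(z)\neq z$. Define an increasing homeomorphism $k$ that agrees with $h$ outside these intervals, and whose only fixed point in $(u,v)$ is $z$. Then $k$ and $g$ have no common fixed point in $J$.

The map $e=k\circ h^{-1}$ is supported in $J$, and tends to the identity as the intervals $[u,v]$ get shorter. By~\eqref{eq:hol}, the holonomies of $\F_e$ along the two loops are $k$ and $g$. So $\Gamma$ has no $\varepsilon$-lift to $\F_e$, for a small $\varepsilon$ independent of $e$. This contradicts the genericity of $\F$, and Lemma~\ref{lem:generic} completes the proof.
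\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qhs}]
A non-compact leaf meets a closed transversal, so a foliation by planes and cylinders is taut. The converse follows from Proposition~\ref{prop:nomeasure} and Theorem~\ref{thm:generic}.
\end{proof}

\section{Exceptional minimal sets}
\label{sec:5}

From now on $M$ is irreducible and atoroidal. A \textit{gap} of a minimal set $K$ is a component of $M-K$. We call a gap \textit{thick} if it contains an entire orbit of the transverse flow. The last step of the argument is an induction on the number of thick gaps:

\begin{prop}
Let $\F\in\X_0(\Phi)$ be a foliation by planes and cylinders, and $K$ a minimal set with $m\geq1$ thick gaps. Then there are a flow $\Psi$ and a foliation by planes and cylinders in $\X_0(\Psi)$ that has a minimal set with fewer than $m$ thick gaps.
\label{prop:reduce}
\end{prop}

\subsection{Describing and refilling the gaps}

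Let $\F\in\X_0(\Phi)$ be a foliation by planes and cylinders, with a minimal set $K\neq M$. As $K$ is not a compact leaf, none of its leaves is isolated. So the completion $\widehat U$ of a gap $U$, obtained by adding its boundary leaves, injects into $M$. The following lemma is a special form of Dippolito's decomposition~\cite{Dip}.

\begin{lem}
Only finitely many gaps are thick. If $U$ is not thick, then $\widehat U$ is a product $L\times[0,1]$ whose fibres are transversals. If $U$ is thick, then $\widehat U$ is the union of a compact \textit{nucleus} $N$ and finitely many \textit{arms} $(S^1\times[0,\infty))\times[0,1]$ whose fibres are transversals. The nucleus is either a product $D\times[0,1]$, or a solid torus whose boundary consists of parallel non-meridional annuli that are alternately horizontal (in $K$) and vertical (in the arms).
\label{lem:gaps}
\end{lem}

\begin{proof}
Cover $M$ by finitely many boxes. In each box, all but at most two components of the complement of $K$ lie between two plaques of $K$. So only finitely many gaps are thick, and outside a compact set each $\widehat U$ is a union of short transversals with both ends on $K$. If a half-orbit stays in a gap, then its limit set misses $K$ by transversality, and contains an orbit. Hence a gap that is not thick is a product.

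Let $U$ be thick. Each boundary leaf of $\widehat U$ meets the compact set above, since otherwise $\widehat U$ would be a product. So there are finitely many boundary leaves, each a plane or a cylinder. Choose small disjoint annular neighbourhoods of the ends of the lower boundary leaves. The transversals over them form the arms, and the closure $N$ of the remainder is compact and connected. The horizontal part of $\partial N$ consists of disks and annuli, and these annuli are essential in $M$ by Novikov's theorem. So a component of $\partial N$ is either a sphere made of two disks and one vertical annulus, or a torus made of annuli that are essential in $M$.

Push such a component into $\inte N$, obtaining a surface $\Sigma$ disjoint from $K$. A sphere bounds a ball. A torus is compressible, and does not lie in a ball because it contains an essential curve, so it bounds a solid torus. Call this ball or solid torus $V$.

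We claim $K\not\subset V$. Suppose otherwise, and take a doubling interval $I$ and a point $y\in K\cap I$. The words of length $k$ in the two holonomy maps take $y$ to $2^k$ distinct points of $I$, along paths in $K$. Lift these paths to the universal cover of $M$, starting from one lift of $y$. By Novikov's theorem they end on $2^k$ distinct lifts of $I$. But they stay in one lift of $V$, which is a cyclic cover of $V$, and each consists of $k$ paths from a fixed compact family. So they can reach only $O(k)$ lifts of $I$, a contradiction.

Since $K$ is connected, it misses $V$. Every component of $\partial N$ meets $K$ and misses $\Sigma$, so it misses $V$ too. Hence $N$ is the union of $V$ and a collar.
\end{proof}

We next replace the foliation and the flow in the gaps by standard models. Each solid torus can be filled with saddles in two ways, and the point of the next lemma is to choose between them.

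\begin{lem}
Suppose $K$ has $m$ thick gaps. There are a flow $\Psi$ and a foliation $\G\in\X_0(\Psi)$, agreeing with $\F$ on $K$, such that:
\begin{enumerate}
\item the closure of every leaf of $\G$ contains $K$;
\item the orbits of $\Psi$ missing $K$ are closed orbits $o_1,\ldots,o_l$, with $0\leq l\leq m$.
\end{enumerate}
If $l\geq1$ and $U$ is the gap containing $o_1$, then moreover:
\begin{enumerate}
\setcounter{enumi}{2}
\item every leaf in $U$ meets $o_1$;
\item there is an oriented core curve $b$ of a cylinder leaf of $K$, with $U$ immediately below it, whose holonomy $h$ at a point $x\in b$ satisfies $h(t)<t$ for all $t<x$ near $x$, and $h(y)\leq y$ for some $y>x$ arbitrarily near $x$.
\end{enumerate}
\label{lem:refill}
\end{lem}

\begin{proof}
For $n\geq1$ let
$$P=\{z\in\mathbb C:|\mathrm{Re}\,z^n|\leq1,\ |\mathrm{Im}\,z^n|\leq1\}.$$
For an $n$-th root of unity $\zeta$, take the quotient of $P\times\R$ by $(z,\theta)\mapsto(\zeta z,\theta+1)$. Its horizontal boundary is $\{\mathrm{Re}\,z^n=\pm1\}$ and its vertical boundary is $\{\mathrm{Im}\,z^n=\pm1\}$. For a sign $\kappa=\pm1$ consider
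$$X=\nabla\,\mathrm{Re}\,z^n+\kappa\,\partial_\theta,\qquad u=\tan\Big(\frac\pi2\,\mathrm{Re}\,z^n\Big)+\kappa\,\theta.$$
Since $Xu>0$, the level sets of $u$ together with the horizontal boundary form a foliation transverse to $X$. The orbits of $X$ fibre the vertical boundary by intervals. If $n\geq 2$, the core $\{z=0\}$ is the only orbit missing the horizontal boundary, and if $n=1$ there is none. Every level set of $u$ meets the core. Along the core of a horizontal annulus, the holonomy on the inner side has no fixed point, and changing $\kappa$ reverses its direction.

Each solid torus nucleus is homeomorphic to one of these models, by a map respecting the upper and lower horizontal boundaries and the fibres of the vertical boundary. Transfer the flow and the foliation to it. On nuclei $D\times[0,1]$ use the product flow and the product foliation. In the arms keep $\Phi$, and extend the foliation from the vertical boundary of the nucleus as a product along $[0,\infty)$. In the other gaps keep $\Phi$ and use product foliations. This defines $\Psi$ and $\G$. The new plaques fit together continuously with $K$, because in each box the heights of the complementary components of $K$ tend to zero.

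Properties (2) and (3) hold by construction. Every leaf in a gap runs out into its thin part and so accumulates on $K$, which gives (1). Thus $K$ is the only minimal set of $\G$. An invariant measure of $\G$ supported on $K$ would also be one for $\F$, so $\G\in\X_0(\Psi)$ by Lemma~\ref{lem:doubling}.

For (4), let $b$ be the core of an upper horizontal annulus of the nucleus of $U$. The set $K$ accumulates on $b$ from above. Each point $y\in K$ just above $x$ satisfies $h(y)\leq y$ or $h^{-1}(y)\leq y$, so we can orient $b$ such that the first holds for a sequence $y\to x$. This choice depends only on $K$. We then choose $\kappa$ in this nucleus so that $h(t)<t$ below $x$.
\end{proof}

\subsection{Diverting the leaves}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Take $\Psi$ and $\G$ from Lemma~\ref{lem:refill}. The condition that the leaf through $z$ meets the orbit through $y$ is open in the foliation, $z$ and $y$ jointly. By Lemma~\ref{lem:refill}(1) it holds for $\G$ and all $(z,y)\in M\times K$. By compactness, $\G$ has an open neighbourhood $\mathcal U\subset\X_0(\Psi)$ in which every leaf of every foliation meets every orbit other than $o_1,\ldots,o_l$. If $l=0$, Theorem~\ref{thm:generic} gives a foliation by planes and cylinders in $\mathcal U$, whose minimal sets have no thick gap. So assume $l\geq1$.

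\medskip
\textbf{Claim.} Some foliation in $\mathcal U$ has the property that all its leaves meet $o_1$.

\begin{proof}[Proof of the claim]
Let $U,b,h,x$ be as in Lemma~\ref{lem:refill}. Both sides of $b$ in its leaf are non-compact, so Lemma~\ref{lem:tube} gives a tube for $\G$ with $\Gamma=b$ and $\sigma$ ending at $x$. Fix $t_0<x$ so close to $x$ that~\eqref{eq:hol} applies on $[h(t_0),x]$, and that $h(t)<t$ on $[t_0,x)$. By Lemma~\ref{lem:refill}(3), every point of $[h(t_0),t_0]$ is joined to $o_1$ by a leafwise path. By compactness these paths can be chosen in a compact set $C\subset U$.

Restrict the tube to a transversal $J=[x',y]$, with $t_0<x'<x<y$ and $h(y)\leq y$. The strip through $x$ lies in $K$. So if $J$ is short enough, the restricted tube misses $C$. By Lemma~\ref{lem:shear} we can also assume that $\G_e\in\mathcal U$ for every $e\in\Homeo_+(J)$. Take
$$e(r)=x'+\frac{r-x'}{y-x'}\Big(\min\{r,h^{-1}(r)\}-x'\Big).$$
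This is an increasing homeomorphism of $J$, because $h^{-1}(x')>x'$ and $h^{-1}(y)\geq y$. It satisfies $e(r)<h^{-1}(r)$ for $r\in[x',y)$. Therefore $e\circ h(t)<t$ for all $t\in[t_0,y)$.

Let $L$ be a leaf of $\G_e$. It meets the part of the tube over $\inte J$. Otherwise it would be a leaf of $\G$ missing $\inte J$, contrary to Lemma~\ref{lem:refill}(1). Moving within the tube, we see that $L$ meets $\inte J$ itself. Now travel around $b$ repeatedly. By~\eqref{eq:hol} the successive points are given by iterating $e\circ h$. They decrease until they fall below $x'$, where $e\circ h=h$, and so one of them lies in $[h(t_0),t_0]$. From there a path in $C$ leads to $o_1$. This path misses the tube, so it lies in $L$.
\end{proof}

The property in the claim is open, by the same compactness argument as above. So by Theorem~\ref{thm:generic} it holds for some foliation by planes and cylinders in $\mathcal U$. A minimal set of this foliation meets every orbit except possibly $o_2,\ldots,o_l$. It therefore has at most $l-1<m$ thick gaps.
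\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (3) implies (2), and (2) implies (1) because a non-compact leaf meets a closed transversal.

Assume (1). By Proposition~\ref{prop:nomeasure} and Theorem~\ref{thm:generic}, $M$ has a foliation by planes and cylinders without invariant measure. Applying Proposition~\ref{prop:reduce} finitely many times, we may assume that it has a minimal set $K$ with no thick gap. If $K=M$ we are done.

Otherwise, by Lemma~\ref{lem:gaps}, the completion of every gap is a product $L\times[0,1]$ whose fibres are transversals. These transversals are pairwise disjoint, since no leaf of $K$ is isolated. Collapse each of them to a point. Each such transversal, and each other point of $K$, has a saturated neighbourhood $D\times[\alpha,\beta]$ in which $K$ is the product of $D$ with a Cantor set. There the quotient is the product of $D$ with an interval. So the quotient of $M$ is a closed 3-manifold with a co-oriented foliation. The collapsed sets are cellular, so this manifold is homeomorphic to $M$ by~\cite{Arm}.

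The collapse identifies the two boundary leaves of each gap by a homeomorphism, and is injective on each leaf of $K$. So every leaf of the quotient is a plane or a cylinder. Every leaf is dense, because $K$ is minimal and maps onto the quotient.
\end{proof}

\end{document}
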